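\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}{Example}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\erfc}{erfc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\us}{\underline{s}}
\newcommand{\os}{\overline{s}}

\begin{document}
\title{Streamlines of Infinity-Harmonic Potentials\\ in Arbitrary Convex Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small \textsc{Abstract:} \textsf{In every convex ring in $\R^n$, a streamline of the $\infty$-potential keeps its speed until it meets another one, and the meetings take place on a countably $(n-1)$-rectifiable set. In the plane we remove all assumptions from the theorem of Lindgren and Lindqvist on attracting streamlines, and we obtain the potential from an obstacle problem for the heat equation. This locates the meeting points, decides whether the potential is smooth outside the $\infty$-ridge, and gives the sharp Sobolev regularity $W^{2,q}_{\rm loc}$, $q<3/2$.}}

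\tableofcontents

\bigskip
{\small \textsf{AMS Classification 2020}: 35J70, 35J94, 35B65, 35R35, 49N60.}

{\small \textsf{Keywords}: Infinity-Laplace Equation, convex rings, streamlines, obstacle problem}

\section{Introduction}
The absolutely minimizing Lipschitz extensions of G. Aronsson \cite{A1} are the solutions of the $\infty$-Laplace Equation
$$\Delta_\infty u\,=\,\langle D^2u\,\nabla u,\nabla u\rangle\,=\,0.$$
The parts of its theory closest to our subject are
\begin{itemize}
\item viscosity solutions and their uniqueness, \cite{BDM}, \cite{J};
\item regularity in the plane, \cite{S}, \cite{KZZ}, and recently $C^{1,1/3}$, \cite{X};
\item potentials of convex rings, \cite{LL1}, \cite{LL2}, \cite{PZZ}, \cite{B1}.
\end{itemize}
Let $\Omega\subset\R^n$ be a bounded convex domain and $K\subset\Omega$ a non-empty compact convex set, scaled so that $\dist(K,\partial\Omega)=1$. The \emph{$\infty$-potential} of the ring $G=\Omega\setminus K$ is the solution $u\in C(\overline G)$ of
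$$\Delta_\infty u=0\ \text{ in } G,\qquad u=0\ \text{ on }\partial\Omega,\qquad u=1\ \text{ on }\partial K.$$
A \emph{streamline} is an integral curve of $\nabla u$ followed from $\partial\Omega$ to $\partial K$, and $|\nabla u|$ is its \emph{speed}. Two streamlines may merge in $G$. Their first common point is then called a \emph{meeting point}.

E. Lindgren and P. Lindqvist \cite{LL2} studied planar rings under two assumptions:
\begin{enumerate}
\item $\nabla u$ is continuous up to $\partial\Omega$;
\item the local extrema of $|\nabla u|$ on $\partial\Omega$ form finitely many points or arcs.
\end{enumerate}
They called the streamlines from the local minima \emph{attracting}, and their union $\Gamma$ the \emph{$\infty$-ridge}. Their main result \cite[Theorems 2 and 3]{LL2} is that a streamline has constant speed, and meets no other, until it reaches $\Gamma$. They also suggested that $u$ is smooth outside $\Gamma$ \cite[Remark 5]{LL2}.

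We remove both assumptions and settle the question of smoothness. Our basic result, proved in Section \ref{sec:unique}, is valid in every dimension.

\begin{thm}[Constant speed]\label{thm:alldim}
Let $G$ be any convex ring in $\R^n$, $n\ge2$. Exactly one streamline starts at each point of $\partial\Omega$, and every point of $G$ lies on a streamline. Let $\Lambda\subset G$ be the set of points lying on more than one.
\begin{enumerate}
\item[(i)] The speed of a streamline is constant until it enters $\Lambda$. From then on it stays in $\Lambda$ and its speed is non-decreasing.
\item[(ii)] $\Lambda$ is covered by countably many Lipschitz images of subsets of $\R^{n-1}$.
\end{enumerate}
\end{thm}

For $n\geq3$, F. Peng, Y. R.-Y. Zhang and Y. Zhou \cite{PZZ} constructed streamlines with non-decreasing speed and left their uniqueness open.

All the remaining results concern $n=2$. Put $\nu=\nu(\theta)=(\cos\theta,\sin\theta)$, let $h_\Omega(\theta)$ and $h_K(\theta)$ be the support functions of $\Omega$ and $K$, and set
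$$\psi_0=e^{-t}h_\Omega(\theta),\qquad \psi_1=1+e^{-t}h_K(\theta),\qquad\psi=\min\{\psi_0,\psi_1\}.$$
Our main tool is the following formula, proved in Section \ref{sec:obstacle}.

\begin{thm}[Obstacle problem]\label{thm:obstacle}
There is a unique continuous function $W(\theta,t)$, $2\pi$-periodic in $\theta$, such that $W=\psi_1$ for $t\le0$ and, in the sense of distributions,
\begin{equation}\label{eq:obstacle}
W\le\psi,\qquad W_t\le W_{\theta\theta},\qquad W_t=W_{\theta\theta}\ \text{ in }\{W<\psi\}.
\end{equation}
The $\infty$-potential is
$$u(x)=\min_\theta\,\sup_t\,\bigl\{W(\theta,t)-e^{-t}x\cdot\nu(\theta)\bigr\},\qquad x\in G.$$
\end{thm}

The link with the heat equation goes back to Aronsson \cite{A2}. K. Brustad used it to find a min-max formula for the square \cite{B1}, and to analyse solutions whose gradient has a Lipschitz inverse \cite{B2}. Building on work of R. Moser \cite{Mos}, K. Xu \cite{X} showed for general planar solutions that the boundary of $\{|\nabla u|<r\}$ consists of streamlines joined at cusps, and that the support functions of such curves obey a heat equation. The local picture that appears below, with cusps, straight segments and the exponent $1/3$, is thus already found in \cite{B2} and \cite{X}. What we add is one global problem determined by $\Omega$ and $K$, and its consequences.

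If a streamline begins with a straight segment of constant speed, we call the maximal such segment a \emph{ray} and its far end the \emph{tip}.

\paragraph{Polygons.} Here the singular points can be identified exactly. See Section \ref{sec:poly}.

\begin{thm}\label{thm:poly}
Let $\Omega$ be a convex polygon and $K$ a point. Then $u$ is $C^\infty$ near $x\in G$ if and only if $x$ is not a meeting point. In particular $u\in C^\infty(G\setminus\Gamma)$. For arbitrary $K$ the same equivalence holds for every $x$ that does not lie on a ray reaching $K$.
\end{thm}

Examples \ref{ex:frame} and \ref{ex:drop} show that smoothness outside $\Gamma$ can fail if $K$ is not a point, and also if $\Omega$ is not a polygon.

\paragraph{General Domains.} The \emph{boundary speed} $g(P)$, $P\in\partial\Omega$, is the limit of the speed at the start of the streamline from $P$. It always exists, and it is $|\nabla u(P)|$ under assumption 1. We call $P$, and the streamline from $P$, \emph{attracting} if
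\begin{enumerate}
\item[(a)] $g$ has a local minimum at $P$ which is strict on at least one side, or
\item[(b)] $P$ is an end of an arc on which $g$ is constant, and not a local maximum point, or
\item[(c)] $g$ is discontinuous at $P$.
\end{enumerate}
The points of types (a) and (b) are at most countable. Under assumptions 1 and 2 only local minima occur, so the next theorem contains \cite[Theorem 3]{LL2}. It is proved in Section \ref{sec:basins}, together with its corollary.

\begin{thm}[Attracting streamlines]\label{thm:attract}
In every planar convex ring, a streamline has constant speed, and meets no other, until it joins an attracting streamline. More precisely, the initial points of the streamlines through $x\in\Lambda$ form a closed arc $[a,b]$ which contains an attracting point, and on this arc
$$g\le g(a)=g(b)=|\nabla u(x)|.$$
\end{thm}

\begin{cor}\label{cor:point}
If $K=\{0\}$, two streamlines meet in $G$ if and only if their initial points belong to the same component of $\partial\Omega\cap\{|x|>1\}$.
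\end{cor}

An attracting streamline need not gain speed all the time. The places where it does are described next; the proof is in Section \ref{sec:rays}.

\begin{thm}[Structure]\label{thm:structure}
In any planar convex ring, the set $E$ of points on rays is closed in $G$. There is a smooth one-dimensional submanifold $R$ of $G\setminus E$, closed in $G\setminus E$, such that:
\begin{enumerate}
\item[(i)] $u\in C^\infty(G\setminus(R\cup E))$.
\item[(ii)] Each component of $R$ is an arc of a streamline with strictly increasing speed. On any arc of a streamline that misses $R$ the speed is constant.
\item[(iii)] Every point of $R$ is a meeting point. Any other meeting point is the tip of a ray.
\item[(iv)] If $x\in R$, then $|\nabla u(y)-\nabla u(x)|\asymp|y-x|^{1/3}$ as $y\to x$ along the level curve.
\end{enumerate}
\end{thm}

The singularities may lie on infinitely many arcs, but their total size is under control.

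\begin{thm}\label{thm:sobolev}
In every planar convex ring, $u\in W^{2,q}_{\rm loc}(G)$ for all $q<3/2$. If $R\ne\emptyset$, then $u\notin W^{2,3/2}_{\rm loc}(G)$.
\end{thm}

Whether $\infty$-harmonic functions belong to these spaces is a known question, cf.\ \cite{KZZ}, \cite{PZZ}. For convex rings it was shown in \cite{PZZ} that the second derivatives are measures. Our proof, in Section \ref{sec:sobolev}, does not cover general planar solutions. We also leave open how $\Lambda$ is determined by the boundary speed when $n\ge3$.

\paragraph{Examples.} Let $u_Q$ be the potential of the square $Q=(-1,1)^2$ with $K=\{0\}$. The claims below are verified at the end of Section \ref{sec:poly}.

\begin{ex}\label{ex:frame}
For $\Omega=(-2,2)^2$ and $K=[-1,1]^2$, the $\infty$-ridge lies on the diagonals, but $u$ is not $C^2$ across the segment $\{1\}\times(1,2)$.
\end{ex}

\begin{ex}\label{ex:drop}
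Let $\Omega$ be the union of the unit disc and $(0,1)^2$, and $K=\{0\}$. The $\infty$-ridge is the diagonal of $(0,1)^2$, but $u$ is not $C^2$ across the segment $(0,1)\times\{0\}$.
\end{ex}

\begin{ex}\label{ex:caustic}
The corners of $Q$ can be rounded so that rays join a curved streamline of constant speed at every point of an arc. Thus the tips are needed in Theorem \ref{thm:structure}(iii), and the straight streamlines in \cite[Proposition 4]{LL2} need not stay straight up to $K$.
\end{ex}

\section{Preliminaries}
We put $u=1$ on $K$ and write
$$K_c=\{x\in\overline\Omega: u(x)\ge c\},\qquad \Sigma_c=\partial K_c,\qquad 0\le c\le1 .$$
The following known facts are used.
\begin{enumerate}
\item The sets $K_c$ are convex, $u\in C^1(G)$, and $0<u<1$, $\nabla u\ne0$ in $G$; see \cite{L} and \cite[Theorem 1.1]{PZZ}. Since $u$ is a minimal Lipschitz extension, $|\nabla u|\le1$ and
\begin{equation}\label{eq:squeeze}
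1-\dist(x,K)\le u(x)\le\dist(x,\partial\Omega).
\end{equation}
\item From any point of $G$ one can follow some integral curve of $\nabla u$, and also some integral curve of $-\nabla u$, out of every compact subset of $G$, in such a way that $|\nabla u|$ does not decrease. This is the $C^1$ form of \cite[Proposition 6.2]{C}; see \cite[Lemmas 2.2 and 2.3]{B2}.
\item If $K$ is a point, then $|\nabla u(x)|\to1$ as $x\to K$; see \cite{SWY} and \cite[Section 1.2]{PZZ}.
\item For $n=2<p$, let $u_p$ be the $p$-harmonic function with the boundary values of $u$. It is real analytic in $G$, $\nabla u_p\ne0$, and its level curves are convex with positive curvature; see \cite{L} and \cite{Ko}. Moreover $u_p\to u$ uniformly, \cite{BDM}, \cite{J}.
\end{enumerate}
A solution of the heat equation is called \emph{caloric}. We use freely that distributional solutions are smooth, and that continuous distributional subsolutions obey the weak and the strong maximum principle.

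\section{Uniqueness of the Streamlines}\label{sec:unique}
In this section $n\ge2$ is arbitrary. We parametrize the integral curves by their level:
$$\ba'(c)=\frac{\nabla u(\ba(c))}{|\nabla u(\ba(c))|^2},\qquad u(\ba(c))=c.$$
By Peano's theorem there is a solution through every point of $G$. Every solution extends to $0<c<1$, because the sets $\{c_1\le u\le c_2\}$ are compact. Convexity gives $\nabla u(x)\cdot(z-x)\ge0$ whenever $u(z)\ge u(x)$. Hence, for any two solutions,
\begin{equation}\label{eq:contract}
\frac{d}{dc}|\ba(c)-\bb(c)|^2\le0,\qquad\text{and}\qquad \frac{d}{dc}|\ba(c)-z|^2\le0\ \text{ for }c\le u(z).
\end{equation}
This is the contraction property familiar from Moreau's sweeping process \cite{Mor}.

In particular, solutions are unique in the upward direction. By Fact 2, the speed is therefore non-decreasing along \emph{every} solution, and so the limit $\ba(1)\in\partial K$ exists. Along the descending curve of Fact 2 the speed is monotone in both directions, that is, constant.

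If $P$ and $P'$ are limit points of $\ba(c)$ as $c\to0$, then \eqref{eq:contract} gives $|P-z|=|P'-z|$ for all $z\in\Omega$. Thus $\ba(0)\in\partial\Omega$ exists. Conversely, let $P\in\partial\Omega$ and take solutions through points $x_k\to P$. By Ascoli's theorem a subsequence converges to a solution $\ba$, and $|\ba(c)-z|\le|P-z|$ for $0<c\le u(z)$. Letting $c\to0$ and then $z\to P$, we get $\ba(0)=P$. By \eqref{eq:contract} this streamline, denoted by $\ba_P$, is unique and
\begin{equation}\label{eq:lip}
|\ba_P(c)-\ba_{P'}(c)|\le|P-P'|.
\end{equation}
The boundary speed $g(P)=\inf_{c>0}|\nabla u(\ba_P(c))|$ is upper semicontinuous. The \emph{basin} of $x\in G$ is the compact set
$$\B(x)=\{P\in\partial\Omega:\ \ba_P(u(x))=x\}.$$

\begin{lemma}\label{lem:basin}
Some streamline has constant speed from $\partial\Omega$ up to $x$, and
$$|\nabla u(x)|=\max_{\B(x)}g.$$
The basin is connected. If $V$ is a neighbourhood of $\B(x)$, then $\B(z)\subset V$ for all $z$ near $x$.
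\end{lemma}

\begin{proof}
The first statement was shown above, and the formula follows from it and the monotonicity of the speed. The last statement follows from the continuity of $(P,c)\mapsto\ba_P(c)$ and compactness. For $0<c<u(x)$, the set $\{\ba_P(c):P\in\B(x)\}$ is a section of the family of all solutions through $x$. It is connected by Kneser's theorem \cite[Chapter II, Theorem 4.1]{H}. By \eqref{eq:lip}, $\ba_P(c)\to P$ uniformly as $c\to0$, so these sets converge to $\B(x)$ in the Hausdorff distance. Hence $\B(x)$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alldim}]
Basins grow along a streamline, so a streamline cannot leave $\Lambda$. If $x\notin\Lambda$, the only streamline through $x$ has constant speed up to $x$ by Lemma \ref{lem:basin}. This proves (i).

If $x\in\Lambda$, the connected set $\B(x)$ has more than one point. It therefore meets a hyperplane $H=\{x_i=q\}$, with $q$ rational, which passes through $\Omega$. The set $\partial\Omega\cap H$ is a Lipschitz image of the sphere $S^{n-2}$, and $(P,c)\mapsto\ba_P(c)$ is locally Lipschitz on $(\partial\Omega\cap H)\times(0,1)$. There are countably many such $H$, and (ii) follows.
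\end{proof}

\section{Basins and Attracting Streamlines}\label{sec:basins}
From now on $n=2$. The basin of $x\in\Lambda$ is then a closed arc $[a,b]$ with $a\neq b$. It is not all of $\partial\Omega$, since the other points of the level curve have basins too.

\begin{lemma}\label{lem:extreme}
If $\B(x)=[a,b]$, then $\ba_a$ and $\ba_b$ have the constant speed $|\nabla u(x)|$ up to $x$.
\end{lemma}

\begin{proof}
Let $c=u(x)$, and take $P_k\to a$ in the complementary open arc $J$. Then $x_k=\ba_{P_k}(c)\to x$. Choose $Q_k\in\B(x_k)\subset J$ so that $\ba_{Q_k}$ has constant speed up to $x_k$. A limit point of $Q_k$ lies in $\B(x)\cap\overline J=\{a,b\}$. If $Q_k\to b$ along a subsequence, the arcs $\B(x_k)$ eventually contain any fixed $P\in J$. Then $x_k=\ba_P(c)\ne x$ along this subsequence, which is absurd. Hence $Q_k\to a$. For $0<c'\le c$ we obtain
$$|\nabla u(\ba_a(c'))|=\lim|\nabla u(\ba_{Q_k}(c'))|=\lim|\nabla u(x_k)|=|\nabla u(x)|.$$
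The same argument applies to $b$.
\end{proof}

\begin{lemma}\label{lem:max}
If $|\nabla u|\le r$ near $y$, then two streamlines of constant speed $r$ cannot have $y$ as their meeting point.
\end{lemma}

\begin{proof}
In a small disc around $y$, the function $u$ is $r$-Lipschitz and grows at the rate $r$ along both curves. So both are straight there. They have the same tangent at $y$, and hence they coincide near $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:attract}]
Let $x\in\Lambda$, $\B(x)=[a,b]$ and $r=|\nabla u(x)|$. Lemmas \ref{lem:basin} and \ref{lem:extreme} give $g\le g(a)=g(b)=r$ on the arc. We look for an attracting point in it. We may assume that $g$ is continuous at each point of $[a,b]$, since otherwise there is a point of type (c).

If $\min_{[a,b]}g<r$, the first point of the arc at which the minimum is attained is an interior point, and it is of type (a).

Suppose that $g\equiv r$ on $[a,b]$. If neither $a$ nor $b$ is of type (b), then $g\le r$ in a neighbourhood of $[a,b]$. Let $y$ be the meeting point of $\ba_a$ and $\ba_b$. Since $\B(y)\subset\B(x)$, Lemma \ref{lem:basin} shows that $|\nabla u|\le r$ near $y$. This contradicts Lemmas \ref{lem:extreme} and \ref{lem:max}.

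Thus every point of $\Lambda$ lies on an attracting streamline. The first assertion now follows from Theorem \ref{thm:alldim}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:point}]
If $g(P)=1$, then $\ba_P$ has length $1$, so $|P|=1$. If $|P|=1$, then $u=1-|x|$ on the radius to $P$ by \eqref{eq:squeeze}, so $g(P)=1$. Hence $\{g<1\}=\partial\Omega\cap\{|x|>1\}$.

If $x\in\Lambda$, then $|\nabla u(x)|<1$ by Lemmas \ref{lem:extreme} and \ref{lem:max}, and so the arc $\B(x)$ lies in $\{g<1\}$. Conversely, let $g<1$ on an arc $[P,P']$. By semicontinuity $g\le r<1$ there. Suppose that $\ba_P$ and $\ba_{P'}$ do not meet. For each $c<1$, the image of the arc in $\Sigma_c$ then contains a point other than $\ba_P(c)$ and $\ba_{P'}(c)$. Its basin lies inside the arc, so its speed is at most $r$. As $c\to1$ this contradicts Fact 3.
\end{proof}

\section{The Obstacle Problem}\label{sec:obstacle}
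Let $h(\theta,c)=\max_{x\in K_c}x\cdot\nu(\theta)$, and call the set of maximum points the \emph{face} $S(\theta,c)$. By Fact 1, $h$ is continuous on $\R\times[0,1]$ and strictly decreasing in $c$. We define
\begin{equation}\label{eq:W}
W(\theta,t)=\min_{0\le c\le1}\bigl\{e^{-t}h(\theta,c)+c\bigr\}.
\end{equation}
The choices $c=0$ and $c=1$ give $W\le\psi$. Put $U=\{W<\psi_0\}$ and $D=\{W<\psi\}$. These sets are open.

\begin{lemma}\label{lem:approx}
The function $h$ is convex in $c$. In the sense of distributions, $W_t\le W_{\theta\theta}$ everywhere, with equality in $D$, and $s=W+W_t$ satisfies $s_{\theta\theta}\le s_t$ in $U$.
\end{lemma}

\begin{proof}
Let $k(\theta,c)$ be the support function of $\{u_p\ge c\}$. By Fact 4, $k\to h$ uniformly as $p\to\infty$. Moreover $k$ is smooth for $0<c<1$, and $\rho=k+k_{\theta\theta}>0$. Differentiating the identity $\nabla u_p(k\nu+k_\theta\nu^\perp)=\nu/k_c$, we find
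$$\partial^2_{\nu^\perp}u_p=\frac1{\rho k_c},\qquad \partial_\nu^2u_p=\frac{k_{\theta c}^2-\rho k_{cc}}{\rho k_c^3}.$$
The equation $(p-1)\partial^2_\nu u_p+\partial^2_{\nu^\perp}u_p=0$ thus takes the well-known form (cf.\ \cite{CS})
\begin{equation}\label{eq:k}
\rho\,k_{cc}=k_{\theta c}^2+\frac{k_c^2}{p-1}.
\end{equation}
So $k_{cc}>0$, and $h$ is convex in $c$.

Let $W_p$ be the minimum of $e^{-t}k(\theta,c)+c$ over $1/p\le c\le1-1/p$. Then $W_p\to W$ locally uniformly. The minimizer $s_p(\theta,t)$ is unique and locally Lipschitz, and
$$\partial_tW_p=s_p-W_p,\qquad\partial_\theta W_p=e^{-t}k_\theta(\theta,s_p).$$
For the elliptic operator $L_p=\partial_\theta^2-\partial_t+\frac1{p-1}(\partial_t^2+\partial_t)$ we get, almost everywhere,
$$L_pW_p=e^{-t}\bigl(\rho+k_{\theta c}\,\partial_\theta s_p\bigr)+\frac{\partial_ts_p}{p-1}.$$
Where $s_p$ is an end point of the interval, $\nabla s_p=0$ a.e., and this expression is positive. Elsewhere $k_c(\theta,s_p)=-e^t$, so that $\partial_\theta s_p=-k_{\theta c}/k_{cc}$ and $\partial_ts_p=k_c/k_{cc}$. There $L_pW_p=0$ by \eqref{eq:k}. On a compact subset of $D$ only the second case occurs for large $p$. Letting $p\to\infty$ gives the claims about $W$.

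On a compact subset of $U$ we have $s_p>1/p$ for large $p$. There $s_p=W_p+\partial_tW_p$ solves $L_ps_p=0$ wherever it is less than its upper bound $1-1/p$. If $\phi$ is smooth, concave and constant near $1-1/p$, it follows that $L_p\phi(s_p)\le0$. Letting $\phi$ tend to the identity, we get $L_ps_p\le0$. Finally, $s_p\to s$ in the sense of distributions.
\end{proof}

By convexity, the minimizers in \eqref{eq:W} form an interval $[\us(\theta,t),\os(\theta,t)]$. The function $\us$ is lower and $\os$ is upper semicontinuous. Both are non-increasing in $t$, and they are the limits of each other from larger and smaller $t$, respectively. Since $e^tW=\min_c\{h+ce^t\}$, they agree with $s=W+W_t$ for a.e.\ $t$. Put
$$T_0(\theta)=\log|h_c(\theta,0+)|\le\infty,\qquad T_1(\theta)=\log|h_c(\theta,1-)|<\infty.$$
Then $U=\{t<T_0(\theta)\}$ and $D=\{T_1(\theta)<t<T_0(\theta)\}$.

If $\nabla u(x)=-e^{-t}\nu(\theta)$, we call $(\theta,t)$ the \emph{coordinates} of $x$. With $c=u(x)$ we then have $x\in S(\theta,c)$ and
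$$h\bigl(\theta,u(x+\tau\nu)\bigr)\ge h(\theta,c)+\tau,\qquad u(x+\tau\nu)=c-e^{-t}\tau+o(\tau),$$
for small $\tau$ of either sign. So $-e^t$ is a subgradient of $h(\theta,\cdot)$ at $c$. In other words,
\begin{equation}\label{eq:minimizer}
u(x)\text{ is a minimizer in \eqref{eq:W} at the coordinates of }x.
\end{equation}
As $|\nabla u|\le1$, it follows that $T_1\ge0$. Thus $W=\psi_1$ for $t\le0$.

\begin{proof}[Proof of Theorem \ref{thm:obstacle}]
We have seen that $W$ is a solution. If $V$ is another one, then $V-W$ is a subsolution in the open set $\{V>W\}\subset D$, which lies in $\{t>0\}$. By the maximum principle this set is empty. By symmetry, $V=W$.

Let $c=u(x)$. For any $\theta$ there is a $t$ for which $c$ is a minimizer, and then
$$W-e^{-t}x\cdot\nu=c+e^{-t}\bigl(h(\theta,c)-x\cdot\nu\bigr)\ge c.$$
For the first coordinate $\theta$ of $x$ we have $h(\theta,c)=x\cdot\nu$, so that $W-e^{-t}x\cdot\nu\le c$ for all $t$. This proves the formula.
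\end{proof}

The next lemma is the key to the geometry.

\begin{lemma}[Concavity]\label{lem:concave}
In $U$ we have $\us=\os=s$. This function is continuous, and it is concave in $\theta$ on every segment $I\times\{t\}\subset U$. In $D$ it is caloric, $0<s<1$, and
$$s_{\theta\theta}=s_t<0.$$
\end{lemma}

\begin{proof}
Let $I\times J\subset U$ be an open rectangle. There $s_{\theta\theta}\le s_t\le0$. For $0\le\phi\in C_0^\infty(J)$, the continuous function
$$\theta\mapsto\int s\phi\,dt=\int W(\phi-\phi')\,dt$$
is therefore concave. Concentrating $\phi$ at $t$ from either side, we see that $\us(\cdot,t)$ and $\os(\cdot,t)$ are concave, hence continuous, on $I$.

For $0\le\chi\in C_0^\infty(I)$, the function $f(t)=\int s\chi\,d\theta$ satisfies $0\ge f'\ge\int s\chi''\,d\theta\ge-\|\chi''\|_{L^1}$. So it has no jumps, which means that $\int(\os-\us)\chi\,d\theta=0$ for every $t$. Thus $\us=\os$, and this function is both upper and lower semicontinuous.

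In $D$ the function $-s_t\ge0$ is caloric. If it vanished at $(\theta,t)\in D$, then by the strong maximum principle it would vanish on $\{\theta\}\times(T_1(\theta),t]$. By continuity in $U$ we would get $s(\theta,t)=s(\theta,T_1(\theta))=1$, which is false in $D$.
\end{proof}

\section{Rays and Cusps}\label{sec:rays}
A corner of $h(\theta,\cdot)$ at some $c\in(0,1)$ would make $s=c$ on a vertical segment in $D$. So there is none, and \eqref{eq:minimizer} has a converse:
\begin{equation}\label{eq:converse}
\text{if $c\in(0,1)$ is a minimizer at $(\theta,t)$, all points of $S(\theta,c)$ have the coordinates $(\theta,t)$.}
\end{equation}
By \eqref{eq:minimizer} and Lemma \ref{lem:concave}, the coordinates of a point of $G$ either lie in $D$ or satisfy $t=T_0(\theta)$. We treat the two cases in turn.

\paragraph{The Hodograph Map.} In $D$ we have $s_t<0$ and $h(\theta,s)=e^t(W-s)=-e^tW_t$. Hence $h$ is smooth near $(\theta,s(\theta,t))$. Differentiating $W=e^{-t}h(\theta,s)+s$ and using $h_c=-e^t$, we get $h_\theta=e^tW_\theta$. Consequently the face $S(\theta,s)$ is the single point
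$$X(\theta,t)=h\nu+h_\theta\nu^\perp=e^t\bigl(-W_t\,\nu+W_\theta\,\nu^\perp\bigr).$$
Thus, with $\theta$ taken modulo $2\pi$, $X$ is a homeomorphism of $D$ onto the open set of points with coordinates in $D$, and
$$u\circ X=s,\qquad\nabla u\circ X=-e^{-t}\nu.$$
The heat equation for $W$ gives
\begin{equation}\label{eq:dX}
dX=e^t\bigl(-\nu\,ds+s_\theta\,\nu^\perp dt\bigr),\qquad|\det DX|=e^{2t}s_\theta^2 .
\end{equation}
We define $R=X(\{s_\theta=0\})$.

\paragraph{The Rays.} When $T_0(\theta)<\infty$, put $\ell(\theta)=\os(\theta,T_0(\theta))$.

\begin{lemma}\label{lem:rays}
Let $x\in G$ have the coordinates $(\theta,t)$. Then $x$ lies on a ray if and only if $t=T_0(\theta)$. The tip of this ray is at the level $\ell(\theta)$. In particular $G\setminus E=X(D)$.
\end{lemma}

\begin{proof}
Write $r=e^{-t}$ and $c=u(x)$. We begin with an observation:
\begin{equation}\label{eq:ascent}
\text{the streamline from $x$ is straight, with speed $r$, up to the level $c'=\os(\theta,t)$.}
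\end{equation}
Indeed, its speed is at least $r$, so it reaches $K_{c'}$ within the length $(c'-c)/r=h(\theta,c)-h(\theta,c')$. No curve from $x$ to $K_{c'}$ is shorter, and equality gives \eqref{eq:ascent}.

If $x$ is on a ray, all levels in $(0,c]$ are minimizers at $(\theta,t)$ by \eqref{eq:minimizer}, and so $t=T_0(\theta)$. The statement about the tip follows from \eqref{eq:minimizer} and \eqref{eq:ascent}.

Conversely, let $t=T_0(\theta)$. Then
\begin{equation}\label{eq:affine}
h(\theta,c')=h(\theta,0)-c'/r,\qquad0\le c'\le c .
\end{equation}
If $S(\theta,c)=\{x\}$, then by \eqref{eq:converse} and \eqref{eq:ascent} the streamline from any point of $S(\theta,c')$, $0<c'<c$, runs straight to $x$ with speed $r$. So $x$ is on a ray.

Otherwise $S(\theta,c)$ is a segment. By continuity we may assume that $x$ is in its relative interior $S^\circ$. Let $N$ be the set of points of $\{0<u\le c\}$ whose upward streamline passes through $S^\circ$. It is relatively open, and $|\nabla u|\le r$ in $N$ by \eqref{eq:converse} and the monotonicity of the speed. As long as the segment $x+\tau\nu$, $\tau\ge0$, stays in $N$, we have $u(x+\tau\nu)\ge c-r\tau$. The opposite inequality follows from \eqref{eq:affine}. Hence $x+\tau\nu\in S(\theta,c-r\tau)$, and the segment is an arc of a streamline of speed $r$ leading to $x$. In particular its end point belongs to $N$, unless it is on $\partial\Omega$. Since $N$ is relatively open, the segment continues to $\partial\Omega$.
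\end{proof}

\begin{lemma}\label{lem:nomerge}
No streamline joins a ray before its tip.
\end{lemma}

\begin{proof}
Let the ray $\ba$ have the coordinates $(\theta,t)$, and suppose that it contains a point of $\Lambda$ below the level $\ell(\theta)$. By Lemma \ref{lem:extreme}, another streamline $\bb$ of constant speed $e^{-t}$ meets $\ba$ at some level $c^*<\ell(\theta)$. Let $(\vartheta(c),t)$ be the coordinates of $\bb(c)$. We claim that
$$\os(\vartheta(c),t)\le c^*\qquad\text{for }c<c^*.$$
Otherwise $\bb$ is straight on $[c,c^*]$ by \eqref{eq:ascent}. Being tangent to $\ba$ at $c^*$, it would then coincide with $\ba$ on $[c,c^*]$.

As $\os(\theta,t)=\ell(\theta)>c^*$, the interval $I=\vartheta([c^*/2,c^*])$ contains $\theta$ and other points. On $I$ we have $T_0\ge t$. By Lemma \ref{lem:concave}, the function $\os(\cdot,t)=\lim_{t'\uparrow t}s(\cdot,t')$ is concave on $I$. But it exceeds $c^*$ at the single point $\theta$, which is impossible for a concave function.
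\end{proof}

\begin{lemma}\label{lem:null}
The speeds of the rays form a set of Lebesgue measure zero.
\end{lemma}

\begin{proof}
It suffices to consider the rays that reach a fixed level $c>0$. Take two of them, with initial points $P_i$, directions $-\nu_i$ and speeds $1/d_i$. The point $P_2-cd_2\nu_2$ lies in $K_c$, so
$$(P_2-cd_2\nu_2)\cdot\nu_1\le P_1\cdot\nu_1-cd_1.$$
Also $(P_1-P_2)\cdot\nu_2\le0$, because $\nu_2$ is an outer normal of $\Omega$ at $P_2$. Therefore $c(d_1-d_2)\le(P_1-P_2)\cdot(\nu_1-\nu_2)$. By symmetry,
$$c\,|d_1-d_2|\le\tfrac14\bigl|(P_1+\nu_1)-(P_2+\nu_2)\bigr|^2 .$$
The points $P_i+\nu_i$ lie on the convex curve $\{\dist(\cdot,\Omega)=1\}$. Dividing it into $m$ arcs of equal length, we cover all values of $d$ by $m$ intervals of length $O(m^{-2})$. Let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
By Lemma \ref{lem:rays}, $E$ is closed in $G$. Where $s_\theta\ne0$, the map $X$ is a local diffeomorphism by \eqref{eq:dX}. So $\nabla u$ is smooth there, and (i) follows.

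Since $s_{\theta\theta}<0$, the set $\{s_\theta=0\}$ consists of smooth graphs $\theta=\vartheta(t)$. By \eqref{eq:dX},
$$\frac{d}{dt}X(\vartheta(t),t)=-e^ts_t\,\nu\neq0 .$$
Thus $R$ is a smooth submanifold made of arcs of streamlines, and on these $t$ decreases strictly in the upward direction. Now consider an arc of a streamline that misses $R$. Off $E$ its speed is locally constant, because $\Delta_\infty u=0$ holds classically there. So the speed takes countably many values off $E$, and a null set of values on $E$ by Lemma \ref{lem:null}. Being continuous, it is constant. This proves (ii).

Let $x=X(\vartheta,t)\in R$. We have $X_\theta=-e^ts_\theta\nu$, and $s(\cdot,t)$ has a strict maximum at $\vartheta$. So the two halves of the curve $\theta\mapsto X(\theta,t)$ are disjoint arcs of streamlines that ascend to $x$, where they form a cusp. Hence $x$ is a meeting point. There are no meeting points where $u$ is smooth, and Lemma \ref{lem:nomerge} completes the proof of (iii).

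On the level curve through $x$ we can use $\theta$ as a parameter, and $dt=-(s_\theta/s_t)\,d\theta$. Then \eqref{eq:dX} gives $dX/d\theta=e^ts_\theta^2|s_t|^{-1}\nu^\perp$, and $s_\theta$ has a simple zero at $\vartheta$. Hence $|X-x|\asymp|\theta-\vartheta|^3$, while $|\nabla u(X)-\nabla u(x)|\asymp|\theta-\vartheta|$. This is (iv).
\end{proof}

\section{Polygons}\label{sec:poly}
Let $\Omega$ be a convex polygon whose sides have the outer normals $\nu(\theta_1),\dots,\nu(\theta_N)$. Between two consecutive angles $\theta_j$ we have $\psi_0=e^{-t}P\cdot\nu$ for a vertex $P$, and this function is caloric. In such a strip, $W-\psi_0$ is a non-positive subsolution which is negative for $t<0$. By the strong maximum principle,
\begin{equation}\label{eq:slits}
T_0(\theta)=\infty\qquad\text{unless }\theta\in\{\theta_1,\dots,\theta_N\}.
\end{equation}
So the contact set $\{W=\psi_0\}$ consists of finitely many slits.

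\begin{proof}[Proof of Theorem \ref{thm:poly}]
Off $E$ the equivalence follows from Theorem \ref{thm:structure}. Consider a ray, say with the coordinates $(0,t_0)$. Put $\ell=\ell(0)$ and $\tau=t-t_0$, and assume that $\ell<1$ or that $K$ is a point. We must show that $u$ is smooth across the ray below the level $\ell$, and that the tip is a meeting point if $\ell<1$.

Near $(0,t_0)$, the function $W$ is caloric off the slit $\{\theta=0,\ \tau\ge0\}$. If $\ell<1$, this holds because $W<\psi_1$ there. If $K=\{0\}$, then $T_1\equiv0$ by Fact 3. So $W$ is caloric off the slits for $t>0$, and $W=1$ for $t\le0$. Being continuous, it is caloric across $t=0$ as well.

\emph{Step 1: the form of $W$.} In a small square $|\theta|,|\tau|<\delta$, let $\widetilde W$ be the caloric function which equals $W$ on the parabolic boundary. The difference $V=\widetilde W-W$ vanishes for $\tau\le0$ and on the lateral sides. On the slit it equals the smooth function $f(\tau)=\widetilde W-e^{-t}h_\Omega(0)$, and
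$$f(0)=0,\qquad f'(0)=(\widetilde W_t+\widetilde W)(0,t_0)=\lim_{t\uparrow t_0}s(0,t)=\ell .$$
By uniqueness in the two halves of the square, $V$ is even in $\theta$. The solution on a half-line with the boundary values $f$ is
$$V_0(\theta,\tau)=\int_0^\tau f'(\tau-\xi)\erfc\Bigl(\frac{|\theta|}{2\sqrt\xi}\Bigr)d\xi\quad(\tau>0),\qquad V_0=0\quad(\tau\le0).$$
By odd reflection, $V-V_0=V_1(|\theta|,\tau)$, where $V_1$ is smooth near the origin and vanishes for $\tau\le0$.

\emph{Step 2: smoothness across the ray.} Substitute $\theta=\sigma z$ and $\tau=\sigma^2$, where $z>0$ and $\sigma$ is small, of either sign. For $\sigma\neq0$ these points lie in $D$. We have
$$V_0=\sigma^2Y(\sigma^2,z),\qquad Y(\tau,z)=\int_0^1f'(\tau(1-\xi))\erfc\Bigl(\frac z{2\sqrt\xi}\Bigr)d\xi,$$
with $Y$ smooth. Hence $\partial_\theta V_0=\sigma Y_z$ and $\partial_\tau V_0=Y+\sigma^2Y_\tau-\frac z2Y_z$ are smooth in $(\sigma,z)$. Differentiating the first formula for $V_0$, we see that $\partial_\tau V_0=\ell\erfc(z/2)$ at $\sigma=0$. The contributions of $V_1$ vanish to infinite order at $\sigma=0$. Thus $W$, $W_\theta$ and $W_t$, and with them $X$ and $s$, extend smoothly across $\sigma=0$, where
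$$s=\ell\erf(z/2),\qquad s_z=\frac{\ell}{\sqrt\pi}e^{-z^2/4}>0 .$$
Since $s_\theta\,dt=2s_z\,d\sigma$, formula \eqref{eq:dX} becomes
$$dX=e^t\bigl(-\nu\,ds+2s_z\,\nu^\perp d\sigma\bigr).$$
This is non-degenerate at $\sigma=0$. As $\nabla u\circ X=-e^{-t_0-\sigma^2}\nu(\sigma z)$ is smooth, $u$ is smooth near each point with $\sigma=0$. Such a point lies in the face $S(0,c)$ with $c=\ell\erf(z/2)$. The level curve has there the curvature
\begin{equation}\label{eq:curv}
\kappa=\frac{z}{2e^{t_0}s_z}=\frac{\sqrt\pi}{2\ell}\,e^{-t_0}\,z\,e^{z^2/4}>0 .
\end{equation}
So the face is a single point. These points therefore make up the ray below its tip, and there is no other ray with this direction.

\emph{Step 3: the tip.} Let $\ell<1$. The smooth function $(\widetilde W+\widetilde W_t)(\cdot,t_0)$ equals $\ell$ at $\theta=0$ and $s(\theta,t_0)$ for $\theta\ne0$. By Lemma \ref{lem:concave} it is strictly concave. On at least one side, $s(\theta,t_0)$ thus increases strictly to $\ell$ as $\theta\to0$. On that side $X(\theta,t_0)$ is an arc of a streamline in $G\setminus E$ which ascends to a point of $S(0,\ell)$. By Lemma \ref{lem:rays} this point is the tip, which is thus a meeting point.

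Finally, the meeting points lie on $\Gamma$ by \cite[Theorem 2]{LL2}.
\end{proof}

\paragraph{The Examples.} By \eqref{eq:squeeze}, $u_Q=1-|x|$ on the axes. So the four half-axes are rays, with $t_0=0$ and $\ell=1$.

In Example \ref{ex:frame}, \eqref{eq:squeeze} gives $u=2-x_2$ on $[-1,1]\times[1,2]$, and likewise on the other three rectangles. By uniqueness, $u(x)=u_Q(x_1-1,x_2-1)$ in $(1,2)^2$. The curvature of the level curves jumps from $0$ to the value \eqref{eq:curv} across $x_1=1$.

In Example \ref{ex:drop} we obtain in the same way $u=u_Q$ in $(0,1)^2$ and $u=1-|x|$ elsewhere. Across the positive $x_1$-axis the curvature jumps from $1/(1-c)$ to $\frac{\sqrt\pi}2ze^{z^2/4}$, where $1-c=\erfc(z/2)$. These values differ, since $\erfc(z/2)<\frac{2}{\sqrt\pi\,z}e^{-z^2/4}$.

For Example \ref{ex:caustic}, let $W$, $s$ and $X$ belong to the square. Fix $t_1>0$ and put $h_1=e^{t_1}W(\cdot,t_1)$. Off the four axial directions $h_1+h_1''=e^{t_1}s>0$, and in these directions $h_1$ takes its minimum value $1$. So $h_1$ is the support function of a convex domain $\Omega_1\subset Q$. Since $e^tW$ is non-decreasing in $t$, the function equal to $W$ for $t\le t_1$ and to $e^{-t}h_1$ for $t\ge t_1$ solves \eqref{eq:obstacle} for the ring $\Omega_1\setminus\{0\}$. For this ring and $0<\theta<\pi/4$ we thus have $T_0(\theta)=t_1$, and there is a ray with the tip $X(\theta,t_1)$. By symmetry and concavity $s_\theta>0$ on this interval. Hence the tips trace a curved streamline of speed $e^{-t_1}$.

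\section{Estimates of the Second Derivatives}\label{sec:sobolev}
In $D$ we write
$$v=s_\theta,\qquad w=-s_t=-v_\theta>0,\qquad\lambda=v^2/w.$$
Both $v$ and $w$ are caloric. Differentiate $\nabla u\circ X=-e^{-t}\nu$ and use \eqref{eq:dX}. Where $v\ne0$ we find, in the basis $\nu,\nu^\perp$,
\begin{equation}\label{eq:hess}
D^2u=e^{-2t}\begin{pmatrix}0&1/v\\1/v&-1/\lambda\end{pmatrix},\qquad dx=e^{2t}v^2\,d\theta\,dt .
\end{equation}
Since $t>0$ in $D$, we have, over one period in $\theta$,
\begin{equation}\label{eq:mass}
\iint_Dv^2\,d\theta\,dt\le|\Omega|,\qquad\iint_Dw\,d\theta\,dt\le2\pi .
\end{equation}

\begin{lemma}\label{lem:entropy}
Let $\Omega$ be a polygon, $1<q<3/2$ and $0\le\eta\in C_0^\infty(0,1)$. Then
$$\iint_D\eta(s)\,\lambda^{-q}v^2\,d\theta\,dt\le C(q,\eta)\,(1+|\Omega|).$$
\end{lemma}

\begin{proof}
Where $v\ne0$, put $y=\log\lambda$, $A=v_\theta/v=-w/v$ and $B=w_\theta/w$. Then
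$$y_\theta=2A-B,\qquad y_t-y_{\theta\theta}=2A^2-B^2,\qquad A_\theta=AB-A^2,\qquad A^2=v^2/\lambda^2 .$$
Let $\gamma=2-q\in(\frac12,1)$, and define the bounded functions
$$\phi(y)=(1+e^{-y})^{-\gamma},\qquad\chi(y)=4\int_0^\infty e^{-\xi}\phi''(y+\xi)\,d\xi .$$
They satisfy $\chi-\chi'=4\phi''$, and $\phi'+\phi''\ge0$ because $e^y\phi'$ is increasing. In the following sum the terms with $AB$ cancel:
\begin{equation}\label{eq:identity}
(\partial_\theta^2-\partial_t)\,\phi(y)+\partial_\theta\bigl(\chi(y)A\bigr)=(\phi'+\phi'')B^2+m(y)A^2,
\end{equation}
where $m=4\phi''-2\phi'+2\chi'-\chi$. The function $m$ is bounded, $|\chi|\le C\min\{1,\lambda^\gamma\}$, and
$$\lim_{y\to-\infty}e^{-\gamma y}m(y)=(2\gamma-1)\Bigl(2\gamma+\frac{4\gamma^2}{1-\gamma}\Bigr)>0 .$$
Hence, with constants depending only on $q$ and $c_q>0$,
$$mA^2\ge c_q\lambda^{-q}v^2-Cv^2,\qquad\chi^2A^2\le C\lambda^{-q}v^2 .$$
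The zeros of $v$ are simple. Near them $\phi(y)$ is $C^1$, the quantities $\partial_\theta\phi(y)$ and $\chi A$ are $O(|v|^{2\gamma-1})$, and $\lambda^{-q}v^2=w^q|v|^{2\gamma-2}$ is locally integrable. So \eqref{eq:identity} holds in all of $D$ in the sense of distributions.

Since $W\le\psi_0$, we have $s\le e^{-t}\operatorname{diam}\Omega$, and so the support of $\eta(s)$ is bounded in $t$. A limit point of it outside $D$ has a minimizer in $(0,1)$. By \eqref{eq:slits} it is one of the finitely many points $(\theta_j,T_0(\theta_j))$. Choose a cut-off function $\zeta$ which vanishes near these points and equals $1$ outside boxes of size $\delta\times\delta^2$ around them, so that
$$\iint\bigl(\zeta_\theta^2+|\zeta_{\theta\theta}|+|\zeta_t|\bigr)\,d\theta\,dt\le CN\delta .$$
Test \eqref{eq:identity} with $\varphi=\eta(s)\zeta^2\in C_0^\infty(D)$:
$$c_q\iint\lambda^{-q}v^2\varphi\le\iint\bigl(Cv^2\varphi+\phi(y)(\varphi_{\theta\theta}+\varphi_t)-\chi A\varphi_\theta\bigr).$$
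Here $(\partial_\theta^2+\partial_t)\eta(s)=\eta''v^2-2\eta'w$ and $A\,\partial_\theta\eta(s)=-\eta'w$. The term $2\chi A\eta\zeta\zeta_\theta$ is absorbed in the left-hand side by Young's inequality. Everything else is at most
$$C\iint\bigl(v^2+w+\zeta_\theta^2+|\zeta_{\theta\theta}|+|\zeta_t|\bigr).$$
Use \eqref{eq:mass} and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sobolev}]
Let $1<q<3/2$, and suppose first that $\Omega$ is a polygon. By \eqref{eq:hess}, the off-diagonal entry of $D^2u$ has square integral at most $\iint_De^{-2t}\,d\theta\,dt\le\pi$. Together with Lemma \ref{lem:entropy} this gives
\begin{equation}\label{eq:uniform}
\int_{G\setminus(R\cup E)}\eta(u)\,|D^2u|^q\,dx\le C(q,\eta)(1+|\Omega|).
\end{equation}
By \eqref{eq:slits} and Lemma \ref{lem:rays}, $E$ consists of finitely many segments and rectangles, on which $u$ is affine. So the continuous function $\nabla u$ is smooth off countably many smooth arcs. Almost every line parallel to an axis meets these arcs in a countable set. Hence $\nabla u$ is locally absolutely continuous on almost every such line. Thus $u\in W^{2,q}_{\rm loc}(G)$, and \eqref{eq:uniform} holds with the integral taken over $G$.

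For general $\Omega$, take circumscribed polygons $\Omega_k\downarrow\Omega$ with $\dist(K,\partial\Omega_k)=1$. By comparison and \eqref{eq:squeeze}, their potentials satisfy
$$u\le u_k\le u+\max_{\partial\Omega}\dist(\cdot,\partial\Omega_k).$$
So $u_k\to u$ uniformly. The bound \eqref{eq:uniform} does not depend on the number of sides, and therefore $u\in W^{2,q}_{\rm loc}(G)$.

Finally, near a point of $R$, \eqref{eq:hess} shows that $|D^2u|^{3/2}dx$ dominates a multiple of $|v|^{-1}d\theta\,dt$. This is not integrable across a simple zero of $v$.
\end{proof}

\end{document}
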